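# Sharp lower bounds for stable commutator length and for the simplicial volume of one-relator groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r\neq1$ lie in the commutator subgroup of a free group, and let $\pi(r)$ be its primitivity rank, an isomorphism invariant of the one-relator group $G_r$. We prove Heuer's conjecture that $\operatorname{scl}(r)\ge(\pi(r)-1)/2$. We also prove that the simplicial volume satisfies $\|G_r\|\ge 2(\pi(r)-2)$, answering a question of Heuer and Löh. Both bounds are sharp. Along the way we prove the Isometry Conjecture of Calegari and Walker and obtain the sharp gap $1/2$ for integral chains in free groups. Finally, we disprove Wilton's conjecture on the stable primitivity rank, a proposed strengthening of Heuer's conjecture.

## 1. Introduction

Let $F$ be a free group of finite rank, let $1\ne r\in[F,F]$, and put $G_r=F/\langle\!\langle r\rangle\!\rangle$. Then $H_2(G_r;\mathbb Z)\cong\mathbb Z$. Heuer and Löh [HL] define the simplicial volume $\|G_r\|$ as the $\ell^1$-seminorm of a generator. They ask how it and $\operatorname{scl}(r)$ reflect the structure of $G_r$.

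Semidetnov [Se] recently showed that $G_r$ does not determine $\operatorname{scl}(r)$. We show that the subgroup structure of $G_r$ nevertheless gives sharp lower bounds for both quantities.

Puder's *primitivity rank* [Pu] is
$$\pi(w)=\min\{\operatorname{rank}A : w\in A\le F,\ w\text{ is not primitive in }A\}.$$
Louder and Wilton [LW1] proved that $\pi(r)$ is the least rank of a non-free subgroup of $G_r$, so it depends only on the group.

Heuer conjectured that $\operatorname{scl}(w)\ge(\pi(w)-1)/2$ [He, Conjecture 6.3.2]. Duncan and Howie [DH] proved $\operatorname{scl}(w)\ge1/2$. This inequality is strict when $\pi(w)\geq3$, by [LW1] (see [HL, Question 1.3(4)]). Cashen and Hoffmann [CH] verified the conjecture for words of length at most $16$ in rank four. To my knowledge, no lower bound tending to infinity with $\pi(w)$ was known.

**Theorem A.** *Let $1\neq w\in[F,F]$. There is a subgroup $A\le F$ with $w\in[A,A]$ and $\operatorname{rank}A\le 2\operatorname{scl}(w)+1$. In particular,*
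$$\operatorname{scl}(w)\ge\frac{\pi(w)-1}{2}.$$

Heuer and Löh ask whether primitivity rank also controls simplicial volume [HL, Question 1.3(4)]. For $\pi(r)\ge3$, positivity of $\|G_r\|$ follows from Linton's theorem that $G_r$ is hyperbolic [Li], but this gives no uniform bound.

**Theorem B.** *For every $1\ne r\in[F,F]$,*
$$\|G_r\|\ge 2(\pi(r)-2).$$

Both inequalities are equalities for $r=[a_1,b_1]\cdots[a_g,b_g]$, where $\pi(r)=2g$, $\operatorname{scl}(r)=g-\frac12$ and $\|G_r\|=4g-4$.

The first step is an isometry theorem. Calegari and Walker [CW] proved that random homomorphisms between free groups preserve scl. Their *Isometry Conjecture* says that every injective homomorphism $F_2\to F$ does so. A finitely generated subgroup $A\le F$ is *compressed* if no subgroup containing it has smaller rank. Every subgroup of rank two is compressed.

**Theorem C.** *If $A\le F$ is compressed, then $\operatorname{scl}_A(C)=\operatorname{scl}_F(C)$ for every chain $C$ that is null-homologous in $A$. In particular, the Isometry Conjecture holds.*

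We prove Theorem A for chains as well as words (Theorem 4.1). This has two further consequences. The first improves Tao's gap of $1/8$ [Ta] to the optimal value.

**Corollary D.**

1. *Every null-homologous integral chain in a free group has scl equal to $0$ or at least $1/2$.*
2. *Every value less than $n/2$ taken by scl on an element of a free group is already taken on an element of $F_n$.*

Wilton introduced the *stable primitivity rank* $s\pi(w)$, which satisfies $s\pi\le2\operatorname{scl}$. He conjectured that $s\pi(w)=\pi(w)-1$ (see [PS, Conjecture 4.7]), which would imply Heuer's conjecture. It has been verified for words of length at most $10$ in rank four [TS]. It fails in general.

**Theorem E.** *There is a word $w\in F_{12}$ with $s\pi(w)\le 19/2$ and $\pi(w)-1\ge10$.*

**Method.** Using theorems of Jaikin-Zapirain and Kielak, we show that a compressed subgroup behaves like a retract in suitable large finite covers, up to a bounded error. This gives Theorem C. Theorem A follows by induction over the graphs in which a chain is null-homologous. Theorem C handles one case of the induction, and a dichotomy for cuts handles the other. For Theorem B we apply the chain version of Theorem A in the fibre of a free-by-cyclic finite-index subgroup of $G_r$.

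## 2. Conventions

We use the following standard facts from [Ca, Chapter 2].

An *integral chain* in a group is a formal sum $C=w_1+\dots+w_k$, where $-w$ is identified with $w^{-1}$. If $C$ is null-homologous, then
$$\operatorname{scl}(C)=\inf\frac{-\chi^-(\Sigma)}{2d}.$$
The infimum is over *admissible surfaces*: compact oriented surfaces mapping to a classifying space whose boundary covers the loops $w_j$ positively, each with total degree $d$. Here $\chi^-$ ignores discs and spheres.

The function scl extends to a seminorm on null-homologous real chains. It vanishes on $w^n-nw$ and on differences of conjugates, and it does not increase under homomorphisms. *Bavard duality* states that
$$\operatorname{scl}(C)=\sup_q \frac{q(C)}{2\delta(q)},$$
where $q$ ranges over homogeneous quasimorphisms of defect $\delta(q)>0$.

We write $I_G$ for the augmentation ideal. For a locally indicable group $G$ and a subfield $k\subseteq\mathbb C$, we write $\mathcal D(kG)$ for the Linnell ring. It is a Hughes-free division ring containing $kG$, and homology with coefficients in it computes $L^2$-Betti numbers [JL].

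## 3. Proof of Theorem C

We use two known results. For an epimorphism $\varphi\colon H\to\mathbb Z$, the Novikov ring $\widehat{\mathbb QH}^{\varphi}$ consists of the formal sums having only finitely many terms below each level of $\varphi$.

**Theorem 3.1** (Jaikin-Zapirain [Ja, Corollary 1.2]). *If $A\le F$ is compressed, then*
$$\mathcal D(\mathbb QF)\otimes_{\mathbb QA}I_A\longrightarrow\mathcal D(\mathbb QF)\otimes_{\mathbb QF}I_F$$
*is injective.*

**Theorem 3.2** (Kielak, a special case of [Ki, Theorem 5.2]). *Suppose $F\neq 1$. If a map of finitely generated free $\mathbb QF$-modules becomes an isomorphism over $\mathcal D(\mathbb QF)$, then there are a finite-index subgroup $H\le F$ and an epimorphism $\varphi\colon H\to\mathbb Z$ such that it becomes an isomorphism after applying $\widehat{\mathbb QH}^{\varphi}\otimes_{\mathbb QH}-$.*

Let $x_1,\dots,x_n$ be a basis of $F$, and let $a_1,\dots,a_p$ be a basis of the nontrivial compressed subgroup $A$. By Theorem 3.1, the vectors $a_i-1$ are independent in the $n$-dimensional space $\mathcal D(\mathbb QF)\otimes I_F$. Extend them to a basis using $n-p$ of the vectors $x_j-1$.

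This gives a free group $E=A*F_{n-p}$ with basis $y_1,\dots,y_n$ and a homomorphism $\iota\colon E\to F$ extending the inclusion of $A$. The map
$$(\mathbb QF)^n\longrightarrow I_F,\qquad e_i\longmapsto\iota(y_i)-1,\tag{1}$$
becomes an isomorphism over $\mathcal D(\mathbb QF)$. Since $A$ is a retract of $E$, it suffices to prove
$$\operatorname{scl}_E(C)\le\operatorname{scl}_F(\iota C)\tag{2}$$
for null-homologous chains $C$ in $E$. By homogeneity and continuity we may take $C$ integral.

Apply Theorem 3.2 to (1), obtaining $H$ and $\varphi$. Choose representatives $g_1,\dots,g_m$ for $H\backslash F$. Define a *height* $h\colon F\to\mathbb Z$ by $h(ug_j)=\varphi(u)$ for $u\in H$.

### Step 1. Expressing edges in terms of higher edges

This step is a relative form of Sikorav's truncation argument. Consider the graph with vertex set $F$, with *$x$-edges* from $g$ to $gx_i$ and *$y$-edges* from $g$ to $g\iota(y_i)$. The height of such an edge is $h(g)$.

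The boundaries of the $mn$ $x$-edges starting at the $g_j$ form a $\mathbb QH$-basis of $I_F$. The image of (1) is the $\mathbb Q$-span of the boundaries of the $y$-edges.

By Theorem 3.2, each basis element $\partial e$ is a finite sum $\sum\nu_l\,\partial f_l$, where the $f_l$ are $y$-edges and the $\nu_l$ lie in the Novikov ring. Truncate the $\nu_l$ at a sufficiently high level. This expresses $\partial e$ as a finite rational combination of boundaries of $y$-edges and of $x$-edges of positive height. Hence the endpoints of $e$ are joined by a path of such edges.

Translating by $H$, we obtain an integer $c\ge1$ with the following property.

$(*)$ *The endpoints of any $x$-edge of height $\ell$ are joined by a path of $x$-edges with heights in $[\ell+1,\ell+c]$ and $y$-edges with heights in $[\ell-c,\ell+c]$.*

### Step 2. A retraction on half of an infinite cover

This step uses a rank stabilisation argument in the spirit of Feighn and Handel [FH]. Put $\Omega=\ker\varphi\backslash F$. The height descends to $\Omega$, and there are $m$ points of each height.

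Let $\mathcal G$ be the groupoid with object set $\Omega$ and arrows $(\omega,g)\colon\omega\to\omega g$ for $g\in F$. It is free on the *$x$-arrows* $(\omega,x_i)$. Call the arrows $(\omega,\iota(y_i))$ the *$y$-arrows*.

A subgroupoid generated by finitely many arrows is free of finite rank. Its rank is the sum, over its nontrivial components, of
$$(\text{number of objects})-1+(\text{rank of a vertex group}).$$
No generating set is smaller than the rank. A generating set of exactly that size is a basis, because finitely generated free groups are Hopfian.

For $j\ge0$, let $\mathcal G_j$ be the subgroupoid with object set $\Omega$ generated by the $x$-arrows with heights in $[1,c]$ and the $y$-arrows with heights in $[-j-c,c]$. Let $r_j$ be its rank.

By $(*)$ and descending induction, $\mathcal G_j$ contains all $x$-arrows with heights in $[-j,c]$. Mapping $\mathcal G$ to the free abelian group on the $x$-arrows shows that $r_j\ge mnj$. On the other hand, $r_{j+1}\le r_j+mn$. Thus $r_j-mnj$ is a non-increasing sequence of non-negative integers, and it is constant from some $j_0$ onwards.

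It follows that $\mathcal G_\infty=\bigcup_j\mathcal G_j$ has a basis consisting of a basis of $\mathcal G_{j_0}$ together with all $y$-arrows of height at most $-b$, where $b=j_0+c+1$. We may therefore define a homomorphism $\psi\colon\mathcal G_\infty\to E$ that is trivial on $\mathcal G_{j_0}$ and satisfies
$$\psi(\omega,\iota(y_i))=y_i\qquad\text{whenever }h(\omega)\le-b.\tag{3}$$
Its domain contains every $x$-arrow of non-positive height.

### Step 3. Averaging

For $L\ge1$, let $\Omega_L=\varphi^{-1}(L\mathbb Z)\backslash F$. The projection $\Omega\to\Omega_L$ restricts to a bijection on the window $\{-b-L<h\le-b\}$.

Let $X_L$ and $Y_L$ be the Schreier graphs of the actions of $F$ and $E$ on $\Omega_L$. They are $mL$-fold covers of the roses for $F$ and $E$, and $\iota$ lifts to a map $Y_L\to X_L$. Label each edge of $X_L$ by the $\psi$-image of its lift starting in the window. This defines a map $\Psi$ from $X_L$ to the rose for $E$.

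An edge $f$ of $Y_L$ now has two labels in $E$: its covering label $\lambda(f)\in\{y_1,\dots,y_n\}$, and the label $\Psi(f)$ of its image path in $X_L$. By (3), these agree unless the lifted path leaves the window. Heights change by a bounded amount along each $x$-arrow. So there are at most $B$ *bad* edges, on which the labels disagree, with $B$ independent of $L$.

Let $\widehat C$ be the full preimage of $C$ in $Y_L$. Lifting admissible surfaces for $\iota C$ to $X_L$ and composing with $\Psi$ gives
$$\operatorname{scl}_E(\Psi\widehat C)\le mL\operatorname{scl}_F(\iota C).\tag{4}$$

Let $q$ be a homogeneous quasimorphism on $E$ with defect $\delta$. Then $q(\lambda\widehat C)=mL\,q(C)$. The loops of $\widehat C$ pass through bad edges at most $B|C|$ times, where $|C|$ is the total word length. Cut them at both ends of each such passage. For either labelling, summing $q$ over the pieces changes its total value by at most $2B|C|\delta$.

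Pieces without bad edges contribute equally for the two labellings. The bad edges contribute zero in total for each labelling. Indeed, the signed number of passages through $f$ is the exponent sum of $\lambda(f)$ in $C$, which is zero. With (4), this gives
$$mL\,q(C)\le q(\Psi\widehat C)+4B|C|\delta\le2\delta\,mL\operatorname{scl}_F(\iota C)+4B|C|\delta.$$
Divide by $mL$ and let $L\to\infty$. Bavard duality gives (2), proving Theorem C. ∎

## 4. Proof of Theorem A

Let $X$ be the rose for $F$. Represent a null-homologous integral chain $C$ of nontrivial elements by a combinatorial immersion $S\to X$, where $S$ is a finite union of oriented, subdivided circles.

A *quotient* is a surjective graph morphism $S\to W$ through which $S\to X$ factors. The graph $W$ may be disconnected, and $W\to X$ need not be an immersion. The map $S\to W$ is always an immersion. Quotients form a finite poset, in which $W'\le W$ means that $S\to W$ factors through $W'$.

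Orient the edges of $W$ using $X$. An *occurrence* of an edge $e$ of $W$ is an edge of $S$ mapping to $e$. It has sign $+$ or $-$ according to its direction. A set of occurrences is *balanced* if its signs sum to zero.

The quotient $W$ is *balanced* if the set of occurrences of each edge is balanced. Equivalently, $[S]=0$ in $H_1(W)$. If $W'$ is balanced and $W'\le W$, then $W$ is balanced.

**Theorem 4.1.** *There is a balanced quotient $W$ with $-\chi(W)\le2\operatorname{scl}(C)$.*

### Pairings

Let $W$ be balanced. A *pairing of degree $d$ over $W$* consists of a $d$-fold cover $\widetilde S\to S$ and a fixed-point-free involution $\mu$ of the edges of $\widetilde S$. Paired edges must map to the same edge of $W$, with opposite signs.

Gluing paired edges gives a graph $\Gamma\to W$. It is the spine of an oriented surface with boundary $\widetilde S$. If $\sigma$ sends each edge of $\widetilde S$ to its successor, the vertices of $\Gamma$ correspond to the cycles of $\sigma\mu$. Put
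$$s(W)=\inf\frac{-\chi(\Gamma)}{d},\qquad \rho(W)=\min\{-\chi(W'):W'\le W\text{ balanced}\},$$
where the infimum is over all pairings over $W$.

Culler's fatgraph description of admissible surfaces ([Cu]; see [CW, §3.2]) says that, for connected $W$, the number $s(W)$ is twice the scl of $S$ in $\pi_1W$. The same holds in any connected graph containing $W$, whether or not $W$ is connected, because pairings do not involve the additional edges.

We will prove
$$s(W)\ge\rho(W)\tag{5}$$
for every balanced quotient. Taking $W$ to be the image of $S$ in $X$ then gives Theorem 4.1.

**Lemma 4.2.** *If $W'\le W$ is balanced and $-\chi(W')=\rho(W)$, then $s(W')=s(W)$.*

*Proof.* Choose a vertex in each of the $k$ components of $W'$. Join a new vertex $o$ to these vertices by $k$ new edges, obtaining $\widehat W'$. Likewise join a new vertex $o$ to their images in $W$ by $k$ new edges, obtaining $\widehat W$. Both graphs are connected, and there is a natural map $\widehat W'\to\widehat W$.

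Let $B\le\pi_1(\widehat W,o)$ contain the image of $\pi_1(\widehat W',o)$. Lift $\widehat W'$ to the cover corresponding to $B$. Its image $\widehat Z$ consists of the image $Z$ of $W'$, one further vertex and $k$ further edges. Since $W'\le Z\le W$, the quotient $Z$ is balanced. Hence
$$\operatorname{rank}B\ge\operatorname{rank}\pi_1\widehat Z=k-\chi(Z)\ge k-\chi(W')=\operatorname{rank}\pi_1\widehat W'.$$
Taking $B$ to be the image of $\pi_1\widehat W'$ shows, by the Hopf property, that $\pi_1\widehat W'\to\pi_1\widehat W$ is injective. Taking $B$ arbitrary shows that its image is compressed. Now apply Theorem C. ∎

A *cut* is a nonempty proper subset $U$ of the occurrences of one edge $e$ of $W$. Given a pairing, its *weight* $\operatorname{wt}(U)$ is the number of pairs with exactly one member over $U$.

Let $W_U<W$ be obtained by replacing $e$ with two parallel edges, one receiving $U$ and the other receiving the remaining occurrences.

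**Lemma 4.3.** *Suppose a pairing of degree $d$ has a cut $U$ with $\operatorname{wt}(U)<d$. Then $W_U$ is balanced and*
$$s(W_U)<\frac{-\chi(\Gamma)}d+1.$$

*Proof.* Among the pairs counted by $\operatorname{wt}(U)$, let $p_+$ have their positive member over $U$, and let $p_-$ have their negative member over $U$. Then $p_+-p_-$ is $d$ times the sum of the signs in $U$. Since $p_++p_-<d$, that sum is zero. Thus $W_U$ is balanced and $p_+=p_-$.

Take one pair of each kind and exchange partners. This multiplies $\mu$ by two transpositions, so it changes the number of cycles of $\sigma\mu$ by at most two. After $p_+$ exchanges we have a pairing over $W_U$ whose graph $\Gamma'$ satisfies
$$-\chi(\Gamma')\le-\chi(\Gamma)+2p_+<-\chi(\Gamma)+d.\qquad∎$$

The *Whitehead graph* $\operatorname{Wh}(v)$ at a vertex $v$ of $W$ has one vertex for each half-edge at $v$. It has one edge for each vertex of $S$ over $v$, joining the two half-edges that $S$ uses there. It has no loops, because $S\to W$ is an immersion. If $h$ is a half-edge of $e$, then the edges of $\operatorname{Wh}(v)$ at $h$ correspond bijectively to the occurrences of $e$.

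**Lemma 4.4.** *If some $\operatorname{Wh}(v)$ is disconnected or has a cut vertex, there is a balanced $W'<W$ with $-\chi(W')\le-\chi(W)$.*

*Proof.* If $\operatorname{Wh}(v)$ is disconnected, split $v$ into two vertices accordingly.

Otherwise write $\operatorname{Wh}(v)=\Lambda_1\cup\Lambda_2$, where both subgraphs contain an edge and their intersection is a single vertex $h$. Orient the edges of $\operatorname{Wh}(v)$ using the orientation of $S$. As $W$ is balanced, in-degree equals out-degree at every vertex. This remains true in $\Lambda_1$ at all vertices other than $h$, and therefore also at $h$.

So the edges of $\Lambda_1$ at $h$ define a balanced cut $U$. In $W_U$ the Whitehead graph at $v$ is disconnected, and we may split $v$ in two. The resulting balanced quotient has one more edge and one more vertex than $W$. ∎

**Lemma 4.5.** *Suppose every Whitehead graph of $W$ is connected and has no cut vertex. If every cut has weight at least $d$ in some pairing, then its graph satisfies $-\chi(\Gamma)\ge-d\,\chi(W)$.*

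*Proof.* Fix a vertex $v$ of $W$. The graph $\operatorname{Wh}(v)$ has an *$st$-numbering* [LEC]. This is a linear order on its vertices in which every vertex except the first and last has both an earlier and a later neighbour. At each such intermediate vertex $h$, the edges leading to earlier vertices define a cut $U_h$.

A vertex $u$ of $\Gamma$ over $v$ determines a closed walk in $\operatorname{Wh}(v)$ of length $\operatorname{val}(u)$. Its positions are the half-edges of $\Gamma$ at $u$. Call a position *monotone* if one of its two neighbours in the walk is earlier and the other is later. A maximum and a minimum of the walk are not monotone, so there are at most $\operatorname{val}(u)-2$ monotone positions.

A position over an intermediate vertex $h$ is an end of a pair of edges of $\widetilde S$. It is monotone exactly when one member of that pair lies over $U_h$ and the other does not. Consequently,
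$$\sum_{u\mapsto v}(\operatorname{val}(u)-2)\ \ge\sum_{h\text{ intermediate}}\operatorname{wt}(U_h)\ \ge\ d\,(\operatorname{val}(v)-2).$$
Summing over $v$ gives $-2\chi(\Gamma)\ge-2d\,\chi(W)$. ∎

*Proof of Theorem 4.1.* We prove (5) by induction in the poset of balanced quotients.

Suppose first that some balanced $W'<W$ has $-\chi(W')=\rho(W)$. Lemma 4.2 and induction give
$$s(W)=s(W')\ge\rho(W')=\rho(W).$$

Otherwise $\rho(W)=-\chi(W)$, and every balanced $W'<W$ has $\rho(W')\ge\rho(W)+1$. By Lemma 4.4, all Whitehead graphs of $W$ are connected and have no cut vertex. Consider any pairing of degree $d$ over $W$.

If every cut has weight at least $d$, Lemma 4.5 gives $-\chi(\Gamma)/d\ge\rho(W)$. If some cut $U$ has weight less than $d$, Lemma 4.3 and induction give
$$\frac{-\chi(\Gamma)}d>s(W_U)-1\ge\rho(W_U)-1\ge\rho(W).$$
This proves (5). ∎

*Proof of Theorem A.* For $C=w$, the graph $W$ of Theorem 4.1 is connected. Let $A$ be the image of $\pi_1W$ in $F$, conjugated so that the loop $S$ represents $w$. Then $w\in[A,A]$ and
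$$\operatorname{rank}A\le1-\chi(W)\le1+2\operatorname{scl}(w).$$
An element of $[A,A]$ is not primitive in $A$, so $\pi(w)\le\operatorname{rank}A$. ∎

*Proof of Corollary D.* (1) If $\operatorname{scl}(C)<1/2$, Theorem 4.1 gives a balanced $W$ with $\chi(W)\ge0$. All its vertices have valence at least two, so $W$ is a union of circles. Thus $C$ is a sum of null-homologous chains in cyclic groups, and $\operatorname{scl}(C)=0$.

(2) Let $w\neq1$ have $\operatorname{scl}(w)<n/2$, and choose $A$ of least rank with $w\in[A,A]$. Then $A$ is compressed, and $\operatorname{rank}A\le n$ by Theorem A. Theorem C gives $\operatorname{scl}_F(w)=\operatorname{scl}_A(w)$, and $A$ is isomorphic to a retract of $F_n$. ∎

## 5. Proof of Theorem B

We may assume $\pi(r)\ge3$. Write $G=G_r=\langle x_1,\dots,x_n\mid r\rangle$. As $r$ is not a proper power, $G$ is locally indicable and its presentation complex is aspherical. By Linton [Li] and Kielak–Linton [KL], $G$ has a finite-index subgroup
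$$G_1=K\rtimes_\theta\mathbb Z$$
with $K$ free, possibly of infinite rank.

Put $k=\overline{\mathbb Q}$, $R=kG$ and $D=\mathcal D(kG)$. For a subgroup $H\le G$, write $D_H=\mathcal D(kH)\subseteq D$. For $\beta\in H_2(H;\mathbb Z)$, define
$$\operatorname{rk}(\beta)=\dim_{D_H}\operatorname{im}\big(\beta\cap-\colon H^1(H;D_H)\to H_1(H;D_H)\big).$$
This rank has two elementary properties.

* If $\beta$ comes from $H_2(Y)$ under a map $Y\to BH$, then $\operatorname{rk}(\beta)\le\dim H_1(Y;D_H)$. This is naturality of the cap product.
* Transfer to a subgroup $H'$ of finite index $m$ multiplies $\operatorname{rk}$ by $m$. Indeed, $D_H=kH\otimes_{kH'}D_{H'}$, and Shapiro's isomorphisms identify the two cap product maps.

Let $\alpha$ generate $H_2(G;\mathbb Z)$. We will prove
$$\|\alpha\|_1\ \ge\ 2\operatorname{rk}(\alpha)\ \ge\ 2(\pi(r)-2).$$

### The norm bounds the rank

**Proposition 5.1.** $\|\alpha\|_1\ge2\operatorname{rk}(\alpha)$.

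*Proof.* Let $\alpha_L$ be the transfer of $\alpha$ to $G_L=K\rtimes_{\theta^L}\mathbb Z$. Transfer multiplies the norm by at most the index, so it suffices to prove the inequality for $\alpha_1$.

Model $BG_L$ by a mapping torus with fibre a graph $BK$. Intersection with a fibre gives the injective Wang homomorphism $H_2(G_L)\to H_1(K)$. It sends all the $\alpha_L$ to the same class $[c]$, where $1\ne c\in K$.

The norm $\|\alpha_1\|_1$ is the infimum of $-2\chi(\Sigma)/d$ over closed oriented surfaces $\Sigma\to BG_1$ that have no sphere components and represent $d\alpha_1$, with $d\geq1$ (see [Ca], [HL]). Fix such a surface. Make it transverse to a fibre, and remove by homotopy all intersection circles that bound discs in $\Sigma$.

The remaining circles form an integral chain $z$ in $K$ homologous to $dc$. Cutting along them gives $2\operatorname{scl}_K(\theta z-z)\le-\chi(\Sigma)$. Put $C_L=\theta^L(c)-c$. Telescoping and the triangle inequality give
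$$2d\operatorname{scl}_K(C_L)\le-L\chi(\Sigma)+4\operatorname{scl}_K(z-dc).\tag{6}$$

The chain $C_L$ lies in a finitely generated free factor of $K$. Theorem 4.1 therefore gives a graph $W_L\to BK$, covered by the two loops of $C_L$, in which $C_L$ is null-homologous and
$$-\chi(W_L)\le2\operatorname{scl}_K(C_L).$$

Attach an annulus along these two loops. The resulting connected complex $Y_L$ maps to $BG_L$, with the annulus running once around the mapping torus. The annulus is a $2$-cycle, because $C_L$ is null-homologous in the graph $W_L$. Its image meets a fibre in $\pm[c]$, so it represents $\pm\alpha_L$.

The group $\pi_1Y_L$ is generated by $2-\chi(W_L)$ elements. Hence
$$L\operatorname{rk}(\alpha_1)=\operatorname{rk}(\alpha_L)\le2-\chi(W_L)\le2+2\operatorname{scl}_K(C_L).$$
Combine this with (6), divide by $L$, and let $L\to\infty$. We obtain $\operatorname{rk}(\alpha_1)\le-\chi(\Sigma)/d$, as required. ∎

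### Torsion-free modules

All modules below are countable left $R$-modules. Unadorned tensor products are over $k$, with the diagonal action. Following [Ja], call a module *torsion-free* if it embeds in a left $D$-vector space.

**Lemma 5.2.** *Let $A$ and $B$ be torsion-free modules, and let $N$ be any module.*

1. *The module $N\otimes A$ is torsion-free.*
2. *$H_2(G;A)=0$ and $\operatorname{Tor}_1^R(D,A)=0$.*
3. *$H_1(G;A\otimes B)=0$.*

*Proof.* (1) It suffices to treat $A=D$. Fix a Conradian left order on $G$. For $\mathbb F=k$ or $\mathbb C$, let $\mathbb F((G))$ be the space of formal series with well-ordered support. By Gräter's theorem [Gr], the left action of $\mathbb FG$ on this space extends to $\mathcal D(\mathbb FG)$.

In particular, $D$ embeds in $k((G))$ as an $R$-module, and $\mathbb C((G))$ is a $D$-vector space. Choose a $k$-linear injection $j\colon N\to\mathbb C$. Then
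$$v\otimes\sum_g a_gg\longmapsto\sum_g a_g\,j(g^{-1}v)\,g$$
is a $G$-equivariant injection $N\otimes k((G))\to\mathbb C((G))$.

(2) The ring $D_{G_1}$ is the Ore localisation of the skew Laurent polynomial ring $\Lambda=D_K\otimes_{kK}kG_1$. Also $D=D_{G_1}\otimes_{kG_1}R$. Therefore
$$\operatorname{Tor}^R_i(D,N)\cong D_{G_1}\otimes_\Lambda\operatorname{Tor}^{kK}_i(D_K,N).$$
The ring $kK$ is hereditary, and $\operatorname{Tor}_1^{kK}(D_K,D_K)=0$ because $D_K$ is a universal localisation of $kK$. It follows that
$$\operatorname{Tor}_2^R(D,-)=0,\qquad\operatorname{Tor}_1^R(D,D)=0.$$
The anti-automorphism $g\mapsto g^{-1}$ of $R$ extends to $D$, so also $\operatorname{Tor}_2^R(-,D)=0$.

Embed $A$ in a $D$-vector space $V$. Since $R$ has global dimension at most two, $\operatorname{Tor}_2^R(-,A)$ embeds in $\operatorname{Tor}_2^R(-,V)=0$. In particular, $H_2(G;A)=0$. Since $\operatorname{Tor}_2^R(D,V/A)=0$, the group $\operatorname{Tor}_1^R(D,A)$ embeds in $\operatorname{Tor}_1^R(D,V)=0$.

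(3) Regard $A$ as a right module $A^{\mathrm{op}}$ using inversion, and embed it in a right $D$-vector space $V'$. The group $H_1(G;A\otimes B)=\operatorname{Tor}_1^R(A^{\mathrm{op}},B)$ lies in an exact sequence between $\operatorname{Tor}_2^R(V'/A^{\mathrm{op}},B)$ and $\operatorname{Tor}_1^R(V',B)$. Both vanish by the proof of (2). ∎

### From the rank to a subgroup

**Proposition 5.3.** *There is a subgroup $P\le G$ with $H_2(P;k)\ne0$ and $b_1^{(2)}(P)\le\operatorname{rk}(\alpha)$.*

*Proof.* We construct a module that carries $\alpha$, and then show that it is a coalgebra. The subgroup $P$ will be the stabiliser of a group-like element.

*The module.* Write $r-1=\sum_i(x_i-1)r_i$ in $kF$, and regard the right Fox derivatives $r_i$ as elements of $R$. They lie in $I_G$ because $r\in[F,F]$. They are not all zero, by asphericity. Put $J=\sum_iRr_i$.

For any module $V$, the second boundary map in the cellular complex computing $H_*(G;V)$ is $v\mapsto(r_iv)_i$. Thus
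$$H_2(G;V)=\{v\in V:Jv=0\}=\operatorname{Hom}_R(R/J,V).\tag{7}$$
We call these elements of $V$ *cycles*.

A class in $H^1(G;D)$ is represented by an $R$-linear map $f\colon I_G\to D$. Its cap product with $\alpha$ is represented, up to sign, by $(f(r_i))_i$. This is a boundary exactly when $f$ can be changed by a coboundary so as to vanish on $J$. Since $\dim H^1(G;D)=n-2$, we get
$$\operatorname{rk}(\alpha)\ge n-2-\kappa,\qquad\text{where }\kappa=\dim_D D\otimes_R(I_G/J).$$

Let $T$ and $M_0$ be the kernel and image of the natural map $I_G/J\to D\otimes_R(I_G/J)$. Then $M_0$ is torsion-free and $\dim D\otimes_RM_0=\kappa$. The map $D\otimes_RT\to D\otimes_R(I_G/J)$ is zero. It is also injective, by Lemma 5.2(2). Hence $D\otimes_RT=0$, and every map from $T$ to a torsion-free module is zero.

Put $M=(R/J)/T$, and let $m\in M$ be the image of $1$. It is a cycle and generates $M$. There is an exact sequence
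$$0\to M_0\to M\xrightarrow{\ \varepsilon\ }k\to0,\qquad\varepsilon(m)=1.$$
Since $J\ne0$, we have $D\otimes_RM=0$. Also $\dim\operatorname{Tor}^R_1(D,k)=n-2$. The long exact sequence and Lemma 5.2(2) now give
$$\dim_D\operatorname{Tor}_1^R(D,M)=n-2-\kappa\le\operatorname{rk}(\alpha).\tag{8}$$

*The comultiplication.* The maps $1\otimes\varepsilon$ and $\varepsilon\otimes1$ give an exact sequence
$$0\to M_0\otimes M_0\to M\otimes M\to M\times_kM\to0,$$
where the last term is the fibre product over $\varepsilon$. By Lemma 5.2(3), the cycle $(m,m)$ lifts to a cycle $t\in M\otimes M$.

By (7), $t$ defines a map $R/J\to M\otimes M$. This map sends $T$ into $M_0\otimes M_0$, which is torsion-free by Lemma 5.2(1). It therefore kills $T$. We obtain a $G$-map
$$\Delta\colon M\to M\otimes M,\qquad\Delta(m)=t,$$
with counit $\varepsilon$.

The difference between $t$ and its flip is a cycle in $M_0\otimes M_0$. The cycle $(\Delta\otimes1)t-(1\otimes\Delta)t$ is killed by applying $\varepsilon$ in any one of the three positions, so it lies in $M_0^{\otimes3}$. Both cycles vanish by Lemma 5.2(1) and (2). As $m$ generates $M$, this shows that $M$ is a cocommutative coalgebra. The group $G$ acts on it by coalgebra automorphisms.

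*The subgroup.* A cocommutative coalgebra over an algebraically closed field is the direct sum of its irreducible components, each containing exactly one group-like element [Sw, §8.0]. Let $\mathcal X$ be the $G$-set of group-like elements of $M$, and let $M_x$ be the component containing $x$. We get a decomposition of $G$-modules
$$M=k\mathcal X\oplus M',\qquad M'=\bigoplus_{x\in\mathcal X}(M_x\cap M_0).$$
The module $M'$ is torsion-free, so it contains no nonzero cycle. Thus $m$ is a nonzero cycle in $k\mathcal X$.

Some orbit $G/P\subseteq\mathcal X$ therefore has $H_2(P;k)=H_2(G;k[G/P])\ne0$. Since $k[G/P]$ is a direct summand of $M$, (8) gives
$$b_1^{(2)}(P)=\dim_D\operatorname{Tor}_1^R(D,k[G/P])\le\operatorname{rk}(\alpha).\qquad∎$$

### Conclusion

We need two further known results.

**(a)** *Every finitely generated non-free subgroup $H\le G$ has $b_1^{(2)}(H)\ge\pi(r)-2$.*

Indeed, $H$ is finitely presented [LW2, Theorem A]. By folding, $H=\pi_1Y$ for a finite connected complex $Y$ immersed in the presentation complex of $G$. By [LW1, Lemma 6.10], such a complex has free fundamental group if $\chi(Y)>2-\pi(r)$. Hence $b_1^{(2)}(H)\ge-\chi(Y)\ge\pi(r)-2$.

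**(b)** (Jaikin-Zapirain, Kudlinska and Sánchez-Peralta [JKS, Theorem 1.4].) *Let $H\le Q$ be finitely generated groups, with $Q$ torsion-free and virtually free-by-cyclic. Suppose $b_1^{(2)}(H)\le b_1^{(2)}(H')$ for every finitely generated $H'$ with $H\le H'\le Q$. Then $H$ is $L^2$-independent in $Q$.*

For $Q\le G$, the conclusion means that $D\otimes_{kH}I_H\to D\otimes_{kQ}I_Q$ is injective.

*Proof of Theorem B.* Take $P$ from Proposition 5.3. It is not locally free, because $H_2(P;k)\ne0$. Among its finitely generated non-free subgroups, choose $H$ minimising the integer $b_1^{(2)}(H)$.

Every overgroup of $H$ is non-free, so (b) applies to every finitely generated $Q$ with $H\le Q\le P$. Passing to the direct limit shows that $D\otimes_{kH}I_H\to D\otimes_{kP}I_P$ is injective. These spaces have dimensions $1+b_1^{(2)}(H)$ and $1+b_1^{(2)}(P)$. By (a) and Propositions 5.3 and 5.1,
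$$\pi(r)-2\le b_1^{(2)}(H)\le b_1^{(2)}(P)\le\operatorname{rk}(\alpha)\le\tfrac12\|G_r\|.\qquad∎$$

## 6. Proof of Theorem E

We recall the definition of $s\pi$ from [PS]. Let $S\to X$ be the immersed circle representing $w$. Then $s\pi(w)$ is the infimum of $-\chi(\Gamma)/d$ over all $d$-fold covers $\widetilde S\to S$ and maps $\widetilde S\to\Gamma$ over $X$, where $\Gamma$ is a finite core graph immersed in $X$. The map $\widetilde S\to\Gamma$ must satisfy three conditions.

* It is *efficient*: it is injective on each fibre of $\widetilde S\to S$.
* It is *algebraic*: the fundamental group of no component of $\Gamma$ splits freely relative to the circles mapping to that component.
* It is not an isomorphism over any component of $\Gamma$.

By Whitehead's lemma, the second condition holds if all Whitehead graphs are connected and have no cut vertex; see [Wi, §2].

In the free group on $a,b,c,s_1,\dots,s_9$, put
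$$(u_1,\dots,u_9)=(a,\ b,\ c,\ ab,\ ab,\ bc,\ bc,\ ca,\ ca),\qquad w=\prod_{j=1}^9s_ju_js_j^{-1}.$$

**The bound $s\pi(w)\le19/2$.** For each $xy\in\{ab,bc,ca\}$, take a rose with petals $x,y$ and a based circle of length two reading $xy$. Each $u_j$ is a loop at the base point of exactly two of these six graphs.

Add vertices $o_1,o_2$. For each $j$, add an $s_j$-edge from $o_1$ to one of those two base points, and an $s_j$-edge from $o_2$ to the other. The resulting connected core graph $\Gamma$ immerses in $X$, and
$$\chi(\Gamma)=2-18-3=-19.$$

The word $w$ is a loop at both $o_1$ and $o_2$. This gives a map from the trivial double cover of $S$. It is efficient by uniqueness of path lifting, and it is not an isomorphism. Its Whitehead graphs are as follows.

* At $o_1$ and $o_2$, they are cycles of length nine.
* At the two vertices of each circle, they are cycles of lengths four and two.
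* At each rose, the graph is a cycle of length seven with one edge doubled and one path of length two doubled.

All are connected and have no cut vertex. Hence $s\pi(w)\le19/2$.

**The bound $\pi(w)\ge11$.** Suppose $w$ is a non-primitive element of a subgroup $A$. Let $Z$ be the image of its loop in the cover of $X$ corresponding to $A$. Then $\pi_1Z$ is a free factor of $A$. The loop crosses every edge of $Z$ at least twice, since a loop crossing some edge exactly once is primitive.

Each letter $s_j$ occurs exactly twice in $w$. So $Z$ has exactly one $s_j$-edge, this edge starts at the base point, and $u_j$ is a loop at its other end.

Delete these nine open edges. Apart from possibly the isolated base point, every remaining component contains a loop $u_j$ and so has $\chi\le0$.

The loop $u_1=a$ is a single edge, which must also be crossed by a loop reading $ab$ or $ca$. Its component therefore has rank at least two. The same holds for $u_2=b$ and $u_3=c$.

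If these three loops lie in one component, that component has rank at least three. Otherwise at least two components have rank at least two. In either case,
$$-\chi(Z)\ge9-1+2=10.$$
Thus $\operatorname{rank}A\ge11$, which proves Theorem E. ∎
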